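\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\bE{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\sym{{\mathrm{Sym}}}
\def\rok{{\mathrm{Rok}}}

\begin{document}
\title{Shannon orbit equivalence of free group actions:\\ the $f$-invariant and Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orbit equivalence does not distinguish the Bernoulli shifts over a free group. We prove that an orbit equivalence whose cocycles have finite Shannon entropy preserves the $f$-invariant. The proof converts Bowen's first moment count for random permutations into a generating partition of an auxiliary action. We then show that the $f$-invariant classifies mixing Markov chains up to Shannon orbit equivalence, that the entropy condition on the cocycles is sharp, and that neither sofic entropy nor Rokhlin entropy is preserved.
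\end{abstract}

\section{Introduction}

Kerr and Li [KL21] call an orbit equivalence {\em Shannon} if its cocycles have finite entropy. Extending a theorem of Austin [Au16] on integrable cocycles, they proved that such an equivalence preserves maximum sofic entropy when each acting group has a w-normal amenable subgroup that is neither locally finite nor virtually cyclic. They later settled the case of $\Z$ [KL22]. These results leave open the case of nonabelian free groups, over which all nontrivial Bernoulli shifts are orbit equivalent [Bo11]. Here we settle that case: the quantity that is preserved is Bowen's $f$-invariant [Bo10a].

The closest earlier work is that of Bowen and Lin [BL22], who proved that bounded orbit equivalence preserves the $f$-invariant (a version of their preprint states this for integrable orbit equivalence). Bounded and integrable cocycles are Shannon. A Shannon cocycle, on the other hand, is subject to no moment condition at all on its word length.

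We first fix notation. Throughout, $G=\langle s_1,\ldots,s_r\rangle$ is a free group of finite rank $r\ge 1$ and $B(m)$ is the ball of radius $m$ about the identity $e$. The {\em Cayley tree} has vertex set $G$ and, for all $g$ and $i$, an edge labeled $i$ directed from $g$ to $s_ig$. An action $G\curvearrowright^T(X,\mu)$ always preserves the measure of a standard probability space. It need not be ergodic.

An {\em observable} is a measurable map $\phi$ from $X$ to a countable set. Its information function is $I_\phi(x):=-\log\mu(\phi^{-1}(\phi(x)))$ and its entropy is $H(\phi):=\int I_\phi\,d\mu$. We write $\phi\vee\psi$ for the pair $(\phi,\psi)$, and $\phi^K:=\bigvee_{g\in K}\phi\circ T_g$ for finite $K\subset G$. The {\em name} of $x$ is $(\phi(T_gx))_{g\in G}$. The observable is {\em generating} if, off a null set, each point is determined by its name. Let $\rok(T)$ be the infimum of $H(\phi)$ over generating observables. For ergodic actions this is the Rokhlin entropy. If $H(\phi)<\infty$, put
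$$F(T,\phi):=(1-2r)H(\phi)+\sum_{i=1}^r H(\phi\vee\phi\circ T_{s_i}).$$

\begin{thm}[{[Bo10a, Bo10c]}]\label{thm:bowen}
The number $f(T):=\inf_m F(T,\phi^{B(m)})\in[-\infty,\infty)$ is the same for all finite-entropy generating observables $\phi$.
\end{thm}
Since $F(T,\phi)\le H(\phi)$, it follows that
\begin{equation}\label{eqn:frok}
f(T)\le\rok(T)
\end{equation}
whenever $\rok(T)<\infty$.

\begin{defn}
Let $S$ and $T$ be actions of $G$ on $(X,\mu)$. A {\em cocycle from $T$ to $S$} is a measurable map $d:G\times X\to G$ such that, almost everywhere,
$$T_hx=S_{d(h,x)}x\quad\textrm{and}\quad d(gh,x)=d(g,T_hx)\,d(h,x).$$
We write $d_i:=d(s_i,\cdot)$ and say that $d$ is {\em Shannon} if $H(d_i)<\infty$ for all $i$. By the cocycle identity, $d(h,\cdot)$ then has finite entropy for every $h$.
\end{defn}
If $S$ and $T$ are essentially free and have the same orbits, then there is exactly one cocycle in each direction, and $d(\cdot,x)$ is a bijection of $G$ for a.e.\ $x$.
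\begin{defn}
Two essentially free actions are {\em Shannon orbit equivalent} if they are measurably conjugate to actions on a common space that have the same orbits and whose two cocycles are Shannon.
\end{defn}
Nothing is lost by using the same group on both sides, since orbit equivalence determines the rank [Ga00]. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $S$ and $T$ be Shannon orbit equivalent, essentially free actions of $G$. If one of them has a finite-entropy generating observable then so does the other, and $f(S)=f(T)$.
\end{thm}

The idea comes from [Bo10d]. Bowen showed there that the number of pairs $(\sigma,\psi)$, where $\sigma:G\to\sym(n)$ is a homomorphism and $\psi$ is a labeling of $\{1,\ldots,n\}$ with nearly the edge statistics of $\phi$, is roughly $n!^r e^{nF(T,\phi)}$. One would like to use the cocycle to convert pairs for $S$ into pairs for $T$. An unbounded cocycle has to be truncated for this, and an error on $\epsilon n$ edges changes the count by a factor of order $n^{\epsilon n}$, which hides the term of interest. We avoid truncation by making the same count inside an infinite system, where the cocycle can be used exactly.

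Let $\Pi_n$ be the set of maps $\pi:G\to\sym(n)$ with $\pi(e)=\mathrm{id}$. Give it the probability measure under which the {\em increments} $\pi(s_ig)\pi(g)^{-1}$, for $g\in G$ and $1\le i\le r$, are independent and uniform.

\begin{defn}
Given $G\curvearrowright^S(X,\mu)$, define an action $S^{(n)}$ on $X^n\times\Pi_n$ by $S^{(n)}_h(x,\pi):=(x',\pi')$, where
$$x'_{\pi(h)j}:=S_hx_j,\qquad \pi'(g):=\pi(gh)\pi(h)^{-1}.$$
\end{defn}
This action preserves the product measure: the increments of $\pi'$ are a translate of those of $\pi$, and $x'$ has law $\mu^n$ for each fixed $\pi$. One can picture $n$ independent copies of the system, lying in sheets over the Cayley tree and renumbered at random above each vertex. Theorem \ref{thm:main} will be deduced from the next estimate.

\begin{thm}\label{thm:second}
Let $S$ and $T$ be actions of $G$ on $(X,\mu)$. Let $d$ be a cocycle from $T$ to $S$ such that $d(\cdot,x):G\to G$ is onto for a.e.\ $x$. Let $\phi$ be a finite-entropy observable that is generating for $S$, and assume that each $d_i$ is a function of $\phi$. Then, as $n\to\infty$,
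$$nf(S)+r\log n!\ \le\ \rok(S^{(n)})\ \le\ nF(T,\phi)+r\log n!+o(n).$$
\end{thm}
Taking $T=S$, $d(h,x)=h$ and the observables $\phi^{B(m)}$ gives a new formula for the $f$-invariant:
$$f(S)=\lim_{n\to\infty}\frac{\rok(S^{(n)})-r\log n!}{n}.$$

When $X$ is a point, $S^{(n)}$ is the action on $K^G/K$ with $K=\sym(n)$. Such quotients go back to Ornstein and Weiss [OW87]. Gaboriau and Seward [GS19] bounded their entropy in terms of cost by recording increments along a graphing. Theorem \ref{thm:second} combines that device with the count in [Bo10d], which supplies the term of order $n$.

Section \ref{sec2} contains the proof of theorem \ref{thm:second} and section \ref{sec3} that of theorem \ref{thm:main}. The orbit equivalences needed for the applications are constructed in section \ref{sec4}.

\subsection{Application I: Bernoulli shifts and Markov chains}

For any set $\Omega$, the group $G$ acts on $\Omega^G$ by the shift $(T_gx)(h)=x(hg)$. The Bernoulli shift with base measure $\kappa$ is the shift with the measure $\kappa^G$. We assume that $\kappa$ is not a point mass, and set $H(\kappa)=\infty$ if $\kappa$ is not purely atomic.

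\begin{cor}
Two Bernoulli shifts over $G$ are Shannon orbit equivalent if and only if their base entropies agree, that is, if and only if they are measurably conjugate.
\end{cor}
\begin{proof}
Equal base entropies imply conjugacy [Or70a, Or70b, St75]. If $H(\kappa)<\infty$ then the $f$-invariant equals $H(\kappa)$ [Bo10a, Bo10c]. If $H(\kappa)=\infty$ then there is no finite-entropy generating observable [KL11]. Now apply theorem \ref{thm:main}.
\end{proof}

Let $(\Omega,\nu)$ be a standard probability space and let $\lambda_1,\ldots,\lambda_r$ be couplings of $\nu$ with itself. Deleting an edge $\{g,h\}$ from the Cayley tree leaves two components, which we call the {\em $g$-side} and the {\em $h$-side}. There is a unique measure on $\Omega^G$ under which $(x(g),x(s_ig))$ has law $\lambda_i$ for all $g,i$ and under which, for all adjacent $g,h$, the conditional law of $x(h)$ given the $g$-side depends only on $x(g)$. It is shift-invariant and is called the {\em Markov measure}. If $\Omega$ is finite and $\nu$ is not a point mass, we call the resulting action $T$ a {\em Markov chain}. In this case $f(T)=F(T,\phi)$ with $\phi(x)=x(e)$ [Bo10c]. A mixing Markov chain is essentially free, because $T_g$ is a mixing transformation for every $g\ne e$.

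Over $\Z$, entropy classifies mixing Markov chains up to conjugacy [FO70]. For $r\ge2$ the $f$-invariant does not [Bo10d], while orbit equivalence identifies all of these chains [Bo18]. The next result identifies an equivalence relation that the $f$-invariant does classify.

\begin{thm}\label{thm:markov}
Two mixing Markov chains over $G$ are Shannon orbit equivalent if and only if they have the same $f$-invariant.
\end{thm}

We do not know whether this extends to all essentially free ergodic actions with finite $f$-invariant when $r\ge 2$.

The construction behind theorem \ref{thm:markov} also shows that the hypothesis of theorem \ref{thm:main} cannot be relaxed to a sublinear moment of the information. A {\em gauge} is a concave nondecreasing function $\chi:[0,\infty)\to[0,\infty)$ with $\chi(0)=0$. Put $H_\chi(\phi):=\int\chi(I_\phi)\,d\mu$. A {\em $\chi$-orbit equivalence} is defined like a Shannon orbit equivalence, with $H_\chi$ in place of $H$.

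\begin{thm}\label{thm:sharp}
Let $r\ge2$ and let $\chi$ be a gauge with $\chi(t)/t\to0$ as $t\to\infty$. Then any two mixing Markov chains over $G$ are $\chi$-orbit equivalent.
\end{thm}

\subsection{Application II: sofic entropy and Rokhlin entropy}

Write $h(\Sigma,T)$ for the sofic entropy of $T$ along a sofic approximation $\Sigma$. We use three facts from [Bo10b]. First, $h(\Sigma,T)\le\rok(T)$. Second, a Bernoulli shift $B$ with finite base entropy $H(\kappa)$ has $h(\Sigma,B)=\rok(B)=H(\kappa)$ for every $\Sigma$. Third, $h(\Sigma,T\times B)=h(\Sigma,T)+H(\kappa)$. The following corollary shows that the theorem of [KL21] becomes false for free groups if it is stated in terms of maximum sofic entropy or Rokhlin entropy.

\begin{cor}
Let $r\ge2$, let $S$ be a Bernoulli shift over $G$ with finite base entropy, and let $C>0$. There is a mixing Markov chain $T$, Shannon orbit equivalent to $S$, such that $\rok(T)\ge h(\Sigma,T)>C$ for some $\Sigma$.
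\end{cor}
\begin{proof}
Let $M$ be the chain with $N$ equally likely states in which, across each edge, the state is resampled with probability $\epsilon>0$ and is otherwise copied. It is mixing, and $f(M)\to-(r-1)\log N$ as $\epsilon\to0$. So we may assume $f(M)<-C$. Let $B$ be a Bernoulli shift on a finite alphabet with base entropy $f(S)-f(M)>C$. Then $T:=M\times B$ is a mixing Markov chain with $f(T)=f(S)$. Since $S$ is conjugate to a Bernoulli shift on a finite alphabet, theorem \ref{thm:markov} applies to $S$ and $T$.

It remains to find $\Sigma$ with $h(\Sigma,M)\ge0$. Let $\phi(x)=x(e)$. By the main theorem of [Bo10d], $f(M)$ is the growth rate of the expected number of labelings that approximate $\phi$ over a uniformly random homomorphism $G\to\sym(n)$. As $f(M)>-\infty$, there are homomorphisms $\sigma_k:G\to\sym(n_k)$ and labelings $\psi_k$ whose $K$-statistics converge to the law of $\phi^K$ for every finite $K$. For $g\ne e$, the upper limit of the proportion of points fixed by $\sigma_k(g)$ is at most the measure of $\{\phi^K=\phi^K\circ M_g\}$. This tends to $0$ as $K$ grows, because $M$ is essentially free. So $\Sigma=\{\sigma_k\}$ is a sofic approximation, and $h(\Sigma,M)\ge0$.
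\end{proof}

\section{Proof of theorem \ref{thm:second}}\label{sec2}

Let $S,T,d$ and $\phi:X\to A$ be as in the theorem. The lower bound follows from (\ref{eqn:frok}) and the next proposition.

\begin{prop}
$S^{(n)}$ has a finite-entropy generating observable, and $f(S^{(n)})=nf(S)+r\log n!$.
\end{prop}

\begin{proof}
In this proof joins are formed using $S$ and $S^{(n)}$. Let
$$\Phi(x,\pi):=\big(\phi(x_1),\ldots,\phi(x_n),\pi(s_1),\ldots,\pi(s_r)\big).$$
Then $\Phi(S^{(n)}_g(x,\pi))$ consists of the values $\phi(S_gx_j)$, rearranged by $\pi(g)$, and the increments on the $r$ edges leaving $g$.

Let $K$ be a finite connected subset of the Cayley tree containing $e$. The increments on the edges leaving vertices of $K$ determine $\pi(g)$ for all $g\in K$. So $\Phi^K$ carries the same information as these $r|K|$ increments together with $\phi^K(x_1),\ldots,\phi^K(x_n)$. Hence $\Phi$ is generating, and by independence
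$$H(\Phi^K)=nH(\phi^K)+r|K|\log n!.$$
We apply this to $B=B(m)$ and to the sets $B\cup Bs_i$, all of which are connected. A finite tree has one more vertex than it has edges, so $\sum_i|B\cap Bs_i|=|B|-1$. Therefore
$$(1-2r)|B|+\sum_{i=1}^r|B\cup Bs_i|=1,$$
and $F(S^{(n)},\Phi^B)=nF(S,\phi^B)+r\log n!$. Take the infimum over $m$.
\end{proof}

For the upper bound we build a second generating observable, which follows the sheets along the edges of $T$. Let $w_i:A\to G$ satisfy $d_i=w_i\circ\phi$, and let $\tau_i:=\phi\vee\phi\circ T_{s_i}$. For $y=(x,\pi)\in X^n\times\Pi_n$ and $a,b\in A$ define
\begin{eqnarray*}
P^i_{a,b}(y)&:=&\{j~:~\tau_i(x_j)=(a,b)\},\\
Q^i_{a,b}(y)&:=&\{j~:~\tau_i(T_{s_i}^{-1}x_j)=(a,b)\}.
\end{eqnarray*}
In [Bo10d, proposition 2.1] a permutation is counted by means of two such partitions and a bijection between each pair of corresponding parts. In our setting the corresponding parts lie above different vertices of the tree.

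\begin{lem}\label{lem:bijection}
Let $w=w_i(a)$. For a.e.\ $y=(x,\pi)$, the permutation $\pi(w)$ maps $P^i_{a,b}(y)$ onto $Q^i_{a,b}(S^{(n)}_wy)$.
\end{lem}

\begin{proof}
Put $z_j:=T_{s_i}^{-1}S_wx_j$. By the definition of $S^{(n)}$, we have $\pi(w)j\in Q^i_{a,b}(S^{(n)}_wy)$ exactly when $\tau_i(z_j)=(a,b)$. If $\tau_i(x_j)=(a,b)$ then $T_{s_i}x_j=S_wx_j$, so $z_j=x_j$. If $\tau_i(z_j)=(a,b)$ then $S_wz_j=T_{s_i}z_j=S_wx_j$, so again $z_j=x_j$. Thus $\tau_i(x_j)=(a,b)$ if and only if $\tau_i(z_j)=(a,b)$.
\end{proof}

Let $N^i_{a,b}(y):=|P^i_{a,b}(y)|$. When the two sets in lemma \ref{lem:bijection} are listed in increasing order, the bijection between them becomes a permutation
$$M^i_{a,b}(y)\in\sym\big(N^i_{a,b}(y)\big).$$
Define
$$\Psi(y):=\big(P^i_{a,b}(y),\,Q^i_{a,b}(y),\,M^i_{a,b}(y)\big)_{a,b\in A,\ 1\le i\le r}.$$
For each $y$ only finitely many of these sets are nonempty, so $\Psi$ has countable range. The next two propositions complete the proof of theorem \ref{thm:second}.

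\begin{prop}
$\Psi$ is generating for $S^{(n)}$.
\end{prop}

\begin{proof}
Fix $y=(x,\pi)$ outside a null set and write $y_g:=S^{(n)}_gy$. We must recover $y$ from the name $(\Psi(y_g))_{g\in G}$. By lemma \ref{lem:bijection} applied to $y_g$, for all $g,i,a,b$ and $w=w_i(a)$ the name determines the bijection
\begin{equation}\label{eqn:bij}
\pi(wg)\pi(g)^{-1}:\ P^i_{a,b}(y_g)\to Q^i_{a,b}(y_{wg}).
\end{equation}

{\bf Claim}. For every $j$ and every $h\in G$, the name determines $g=d(h,x_j)$ and $\pi(g)j$.

This is trivial for $h=e$. Assume it for $h$ and set $j'=\pi(g)j$. The $j'$-th $X$-coordinate of $y_g$ is $S_gx_j=T_hx_j$.

To pass to $s_ih$, read from $\Psi(y_g)$ the pair $(a,b)$ with $j'\in P^i_{a,b}(y_g)$, and put $w=w_i(a)$. Then $d(s_ih,x_j)=wg$, and $\pi(wg)j$ is the image of $j'$ under (\ref{eqn:bij}).

To pass to $s_i^{-1}h$, read off the pair $(a,b)$ with $j'\in Q^i_{a,b}(y_g)$, and put $w=w_i(a)$. Now $a=\phi(T_{s_i^{-1}h}x_j)$, so $d(s_i^{-1}h,x_j)=w^{-1}g$. The index $\pi(w^{-1}g)j$ is the preimage of $j'$ under (\ref{eqn:bij}) with $w^{-1}g$ in place of $g$. The claim follows by induction on the length of $h$.

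Since $d(\cdot,x_j)$ is onto for each $j$, the name determines $\pi$. It then determines $\phi(S_gx_j)$, which is the element $a$ such that $\pi(g)j\in\bigcup_bP^1_{a,b}(y_g)$. As $\phi$ is generating for $S$, it determines each $x_j$.
\end{proof}

\begin{prop}
$H(\Psi)\le nF(T,\phi)+r\log n!+o(n)$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the join of the $2r$ observables $\tau_i$ and $\tau_i\circ T_{s_i}^{-1}$. Each of them determines $\phi$. Conditioning on $\phi$ gives
$$H(\Lambda)\le H(\phi)+2\sum_{i=1}^r\big(H(\tau_i)-H(\phi)\big)=F(T,\phi)+\sum_{i=1}^rH(\tau_i).$$
The sets $P^i_{a,b}$ and $Q^i_{a,b}$ carry the same information as $(\Lambda(x_j))_{j=1}^n$. Once they are given, there are at most $N^i_{a,b}!$ possibilities for $M^i_{a,b}$. Hence
\begin{equation}\label{eqn:a1}
H(\Psi)\le nF(T,\phi)+\sum_{i=1}^r\Big(nH(\tau_i)+\bE\Big[\log\prod_{a,b}N^i_{a,b}!\Big]\Big).
\end{equation}
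The string $(\tau_i(x_j))_{j=1}^n$ is i.i.d. Given its vector of counts $N^i=(N^i_{a,b})_{a,b}$, it is uniformly distributed on a set of size $n!/\prod_{a,b}N^i_{a,b}!$. So
\begin{equation}\label{eqn:a2}
nH(\tau_i)=H(N^i)+\log n!-\bE\Big[\log\prod_{a,b}N^i_{a,b}!\Big].
\end{equation}
By (\ref{eqn:a1}) and (\ref{eqn:a2}),
$$H(\Psi)\le nF(T,\phi)+r\log n!+\sum_{i=1}^rH(N^i).$$

It remains to see that $H(N^i)=o(n)$. For a finite set $C\subset A\times A$, let $\tau_{i,C}$ be obtained from $\tau_i$ by merging all values in $C$ into one. The vector $N^i$ is determined by its coordinates in $C$ and the string $(\tau_{i,C}(x_j))_j$. Thus
$$H(N^i)\le|C|\log(n+1)+nH(\tau_{i,C}).$$
Because $H(\tau_i)<\infty$, we have $H(\tau_{i,C})\to0$ as $C$ increases to $A\times A$.
\end{proof}

\section{Proof of theorem \ref{thm:main}}\label{sec3}

Theorem \ref{thm:main} follows by applying the next proposition twice, the second time with $S$ and $T$ exchanged.

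\begin{prop}
Let $S$ and $T$ be essentially free actions of $G$ on $(X,\mu)$ with the same orbits. Suppose that the cocycle $d$ from $T$ to $S$ is Shannon and that $S$ has a finite-entropy generating observable. Then $T$ has one too, and $f(S)\le f(T)$.
\end{prop}

\begin{proof}
Let $\phi_0$ be a finite-entropy generating observable for $S$, and let $\phi:=\phi_0\vee d_1\vee\cdots\vee d_r$. Then $H(\phi)<\infty$. The identities
$$d(s_ih,x)=d_i(T_hx)\,d(h,x),\qquad d(s_i^{-1}h,x)=d_i(T_{s_i^{-1}h}x)^{-1}\,d(h,x)$$
show that $(\phi(T_hx))_{h\in G}$ determines the bijection $d(\cdot,x)$. Since $\phi_0(S_{d(h,x)}x)=\phi_0(T_hx)$, it also determines $(\phi_0(S_gx))_{g\in G}$, and hence $x$. So $\phi$ is generating for $T$.

For each $m$, the observable $\phi_m:=\bigvee_{h\in B(m)}\phi\circ T_h$ has finite entropy and determines $\phi$. It therefore satisfies the hypotheses of theorem \ref{thm:second}. Cancelling $r\log n!$, dividing by $n$ and letting $n\to\infty$, we obtain $f(S)\le F(T,\phi_m)$. The infimum of the right side over $m$ is $f(T)$.
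\end{proof}

\section{Proof of theorems \ref{thm:markov} and \ref{thm:sharp}}\label{sec4}

One direction of theorem \ref{thm:markov} is theorem \ref{thm:main}. When $r=1$ the other is [FO70], so we assume $r\ge2$. The orbit equivalence will keep $T_{s_1}$ and move the ends of all other edges along its orbits. Moves of this kind are the edge slides of [Bo18]. What is needed here is control of their entropy.

A {\em line} is a coset $\langle s_1\rangle g$. Contracting each line of the Cayley tree to a point gives the {\em tree of lines}, whose edges are the edges labeled $2,\ldots,r$. From now on, the index $i$ runs over $2,\ldots,r$ unless we say otherwise.

\begin{defn}
Let $R$ be an ergodic invertible transformation of a nonatomic standard probability space $(\Omega,\nu)$. For each $i$ let $u_i$ and $v_i$ be observables on $\Omega$ with a common law $p_i$, called the $i$-th {\em type law}. Let $L(R,u,v)$ be the shift on $\Omega^G$ with the Markov measure in which $\lambda_1$ is the law of $(\omega,R\omega)$ and
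$$\lambda_i:=\sum_cp_i(c)\ \nu(\,\cdot\,|\,u_i=c)\times\nu(\,\cdot\,|\,v_i=c).$$
\end{defn}
Thus $x(e)$ has law $\nu$, $x(s_1g)=Rx(g)$, and the measure is characterized by two further rules.
\begin{enumerate}
\item[(a)] If $h=s_ig$ then, given the $g$-side, $x(h)$ has law $\nu(\,\cdot\,|\,v_i=u_i(x(g)))$.
\item[(b)] If $h=s_i^{-1}g$ then, given the $g$-side, $x(h)$ has law $\nu(\,\cdot\,|\,u_i=v_i(x(g)))$.
\end{enumerate}

\begin{lem}\label{lem:lines}
Every mixing Markov chain $T$ is conjugate to some $L(R,u,v)$, where $R$ is conjugate to a Bernoulli shift over $\Z$ of finite entropy $h(R)$, the type laws have finite support, and
$$f(T)=h(R)-\sum_{i=2}^rH(p_i).$$
\end{lem}

\begin{proof}
Let $z\in A^G$ be a sample of the chain. Put
$$x(g):=\big(z(s_1^kg),\,z(s_2s_1^kg),\ldots,z(s_rs_1^kg)\big)_{k\in\Z}\in\Omega:=(A^r)^\Z.$$
The map $z\mapsto x$ is injective and equivariant. Let $\nu$ be the law of $x(e)$ and let $R$ be the shift on $\Omega$. At time $k=0$, let $v_i$ read the first coordinate and let $u_i$ read the $i$-th. Both have the law of $z(e)$.

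Let $h=s_ig$. The values of $x$ on the $g$-side carry the same information as the values of $z$ on the $g$-side together with $z(h)=u_i(x(g))$, while $x(h)$ is a function of $z$ on the $h$-side. So (a) follows from the Markov property of $z$. Now let $h=s_i^{-1}g$. On the $g$-side, $x$ and $z$ carry the same information, while $x(h)$ is a function of $z$ on the $h$-side and of $z(g)=v_i(x(g))$. This gives (b).

Under $\nu$ the first coordinates form a mixing Markov chain with at least two states. Given them, the other coordinates are drawn independently at each time. So $R$ is a mixing finite-state Markov shift of positive entropy, and it is Bernoulli by [FO70]. Its entropy is $\sum_{i=1}^rH(z(s_i)\,|\,z(e))$. Subtracting $(r-1)H(z(e))$ gives $f(T)$.
\end{proof}

The next lemma is a form of state splitting.

\begin{lem}\label{lem:split}
Let $q_i$ be a probability measure on a countable set $D_i$, and let $B$ be the Bernoulli shift over $\Z$ with base measure $q_2\times\cdots\times q_r$. Then $L(R,u,v)$ is conjugate to some $L(R\times B,u',v')$ whose type laws are $p_i\times q_i$.
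\end{lem}

\begin{proof}
Since $\nu$ is nonatomic, there is an observable $\xi_i:\Omega\to D_i$ that has law $q_i$ and is independent of $u_i$. For a sample $x$ of $L(R,u,v)$, put $x'(g):=(x(g),\eta(g))$, where
$$\eta(g)_{i,k}:=\xi_i\big(x(s_i^{-1}s_1^kg)\big)\qquad(k\in\Z).$$
The map $x\mapsto x'$ is injective and equivariant, and $x'(s_1g)=(R\times B)x'(g)$. Define
$$u_i'(\omega,\eta):=(u_i(\omega),\xi_i(\omega)),\qquad v_i'(\omega,\eta):=(v_i(\omega),\eta_{i,0}).$$
Given $x(g)$, the variables $x(s_i^{-1}s_1^kg)$ are independent, and by (b) each has the law of $\nu$ conditioned on a value of $u_i$. So the $\eta(g)_{i,k}$ have laws $q_i$ and are independent of one another and of $x(g)$. Thus $x'(e)$ has the product law, which we call $\nu'$.

Let $h=s_ig$. On the $g$-side, $x'$ and $x$ carry the same information. Given it, $x(h)$ obeys (a) and $\eta(h)_{i,0}=\xi_i(x(g))$. The other entries of $\eta(h)$ come from the $h$-side, so they are independent with their usual laws, as before. Hence $x'(h)$ has conditional law $\nu'(\,\cdot\,|\,v_i'=u_i'(x'(g)))$.

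Let $h=s_i^{-1}g$. Now $x'$ on the $g$-side carries the same information as $x$ on the $g$-side together with $\xi_i(x(h))=\eta(g)_{i,0}$. All entries of $\eta(h)$ come from the $h$-side. By (b), $x'(h)$ has conditional law $\nu'(\,\cdot\,|\,u_i'=v_i'(x'(g)))$.
\end{proof}

Now let $\chi$ be any gauge. The choice $\chi(t)=t$ is allowed and gives $H_\chi=H$. A gauge is subadditive and satisfies $\chi(t)\le\chi(1)(1+t)$. Suppose $\phi$ has law $p$, and let $q$ be any other probability vector on its range. Then $I_\phi\le-\log q(\phi)+q(\phi)/p(\phi)$, and the last term has mean at most $1$. By Jensen's inequality,
\begin{equation}\label{eqn:code}
H_\chi(\phi)\le\bE\big[\chi(-\log q(\phi))\big]+\chi(1).
\end{equation}
Taking $q$ to be a product of marginals gives $H_\chi(\phi\vee\psi)\le H_\chi(\phi)+H_\chi(\psi)+\chi(1)$. Also, $H_\chi$ does not increase when an observable is replaced by a function of it.

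The following lemma is the classical exhaustion argument for the full group, with an estimate added.

\begin{lem}\label{lem:match}
Let $u,u'$ be observables on $(\Omega,\nu)$ with the same law $p$, and suppose $H_\chi(u)<\infty$. There is an invertible measure-preserving map $\theta(\omega)=R^{k(\omega)}\omega$ such that $u'=u\circ\theta$ and $H_\chi(k)<\infty$.
\end{lem}

\begin{proof}
Fix $c$ with $p(c)>0$. Let $E_0:=\{u'=c\}$ and $E_0':=\{u=c\}$. Suppose $E_t$ and $E_t'$ have been defined and both have measure $m_t$. By the mean ergodic theorem there is an integer $k_t$ such that $C_t:=E_t\cap R^{-k_t}E_t'$ has measure at least $m_t^2/2$. On $C_t$ set $k:=k_t$ and $\zeta:=t$. Put $E_{t+1}:=E_t\setminus C_t$ and $E_{t+1}':=E_t'\setminus R^{k_t}C_t$.

We have $m_{t+1}\le m_t(1-m_t/2)$, so $1/m_{t+1}\ge1/m_t+1/2$ as long as these measures are positive. Hence
$$\nu(\zeta\ge t\,|\,u'=c)=\frac{m_t}{p(c)}\le\frac1{1+p(c)t/2}.$$
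In particular $m_t\to0$. Doing this for every $c$ therefore defines an invertible measure-preserving $\theta$ with $u'=u\circ\theta$. The same bound gives $\nu(p(u')\zeta\ge y)\le1/(1+y/2)$ for all $y>0$, so $\log(2+p(u')\zeta)$ is integrable.

The numbers
$$q(c,t):=\frac{p(c)}{1+p(c)t}-\frac{p(c)}{1+p(c)(t+1)}\ \ge\ \frac{p(c)^2}{(2+p(c)t)^2}\qquad(t\ge0)$$
sum to $1$, and
$$-\log q(u',\zeta)\le2I_{u'}+2\log(2+p(u')\zeta).$$
So $H_\chi(u'\vee\zeta)<\infty$ by (\ref{eqn:code}). Finally, $k$ is a function of $u'\vee\zeta$.
\end{proof}

\begin{prop}\label{prop:slide}
Suppose $L(R,u,v)$ and $L(R,u',v')$ are essentially free and have the same type laws. If $H_\chi(u_i)<\infty$ for all $i$, then they are $\chi$-orbit equivalent.
\end{prop}

\begin{proof}
Lemma \ref{lem:match} provides maps $\theta_i(\omega)=R^{k_i(\omega)}\omega$ and $\rho_i(\omega)=R^{l_i(\omega)}\omega$ with
\begin{equation}\label{eqn:types}
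u_i'=u_i\circ\theta_i,\qquad v_i=v_i'\circ\rho_i
\end{equation}
and with $H_\chi(k_i)$ and $H_\chi(l_i)$ finite. Let $T=L(R,u,v)$. Define transformations of $\Omega^G$ by
$$\hat\theta_i(x):=T_{s_1}^{k_i(x(e))}x,\qquad\hat\rho_i(x):=T_{s_1}^{l_i(x(e))}x.$$
Since $R$ is aperiodic, $\theta_i$ and $\rho_i$ permute the vertices of almost every line. So $\hat\theta_i$ and $\hat\rho_i$ are invertible and measure-preserving. Define an action $T'$ on the same space by
$$T'_{s_1}:=T_{s_1},\qquad T'_{s_i}:=\hat\rho_i\,T_{s_i}\,\hat\theta_i.$$
Then $T_{s_i}=\hat\rho_i^{-1}T'_{s_i}\hat\theta_i^{-1}$, so $T$ and $T'$ have the same orbits. In either direction there is a cocycle whose value at $s_1$ is $s_1$ and whose value at $s_i$ is $s_1^ls_is_1^k$, where up to sign $k$ has the law of $k_i$ and $l$ has the law of $l_i$. These cocycles have finite $H_\chi$.

Let $x'(g):=(T'_gx)(e)$. The map $x\mapsto x'$ intertwines $T'$ with the shift. So it suffices to prove two claims.

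{\bf Claim 1}. $x'$ determines $x$.

{\bf Claim 2}. $x'$ is distributed according to $L(R,u',v')$.

To apply $\hat\theta_i^{\pm1}$ or $\hat\rho_i^{\pm1}$ to a point, one applies a power of $T'_{s_1}$ that depends only on the $e$-coordinate of that point. By induction on the length of $g$, we can therefore compute from $x'$ an element $g'$ with $T_gx=T'_{g'}x$. Then $x(g)=x'(g')$. This proves claim 1.

For claim 2, observe that the labeled graph of $T'$ on the orbit of $x$ arises from that of $T$ as follows. The lines are unchanged. Each edge labeled $i$ has its tail moved along its line by $\theta_i^{-1}$ and its head moved along its line by $\rho_i$. So the two graphs have the same tree of lines. An edge labeled $i$ has a {\em type}, the common value of $u_i$ at its tail and $v_i$ at its head. By (\ref{eqn:types}), this is also the value of $u'_i$ at its new tail and of $v_i'$ at its new head.

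Let $\cF_m$ be the $\sigma$-algebra generated by the values of $x$ on the lines at distance at most $m$ from $\langle s_1\rangle$ in the tree of lines. It determines $x'$ on the lines at distance at most $m$. It also determines the correspondence between the old and new edges that lead from distance $m$ to distance $m+1$, and their types. Given $\cF_m$, the values of $x$ at the far ends of these old edges are independent. Consider one such edge, with label $i$ and type $c$.

If it points outward, the value $\omega$ at its far end has law $\nu(\,\cdot\,|\,v_i=c)$. The value at the far end of the new edge is $\rho_i(\omega)$, which has law $\nu(\,\cdot\,|\,v'_i=c)$ by (\ref{eqn:types}). If it points inward, $\omega$ has law $\nu(\,\cdot\,|\,u_i=c)$. The new value is $\theta_i^{-1}(\omega)$, which has law $\nu(\,\cdot\,|\,u'_i=c)$.

So, given $x'$ up to distance $m$, the lines at distance $m+1$ are filled independently according to (a) and (b) for $u',v'$. Since $x'(e)=x(e)$ has law $\nu$, claim 2 follows by induction on $m$.
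\end{proof}

\begin{proof}[Proof of theorem \ref{thm:markov}]
Let $T$ and $\widetilde T$ be mixing Markov chains with $f(T)=f(\widetilde T)$. Lemma \ref{lem:lines} represents them using Bernoulli transformations $R,\widetilde R$ and type laws $p_i,\tilde p_i$. Apply lemma \ref{lem:split} to the first with $q_i=\tilde p_i$ and to the second with $q_i=p_i$. After renaming values, both systems have type laws $p_i\times\tilde p_i$. The new transformations along the lines are Bernoulli, with entropies
$$h(R)+\sum_{i=2}^rH(\tilde p_i)\quad\textrm{and}\quad h(\widetilde R)+\sum_{i=2}^rH(p_i).$$
These are equal because $f(T)=f(\widetilde T)$. By Ornstein's theorem [Or70a] we may identify the two transformations. Proposition \ref{prop:slide} with $\chi(t)=t$ finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:sharp}]
For $j\ge1$ choose $t_j\ge4^j$ with $\chi(t_j)/t_j\le2^{-j}$. Take $\lceil e^{t_j}/t_j\rceil$ atoms of mass $e^{-t_j}$. Their total mass lies between $1/t_j$ and $2/t_j$, and $\sum_j2/t_j<1$. All of these atoms, together with one more carrying the remaining mass, form a probability vector $q$ with $H(q)=\infty$ and $H_\chi(q)<\infty$.

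Repeat the previous proof using $\tilde p_i\times q$ and $p_i\times q$ in lemma \ref{lem:split}. Both systems now have type laws $p_i\times\tilde p_i\times q$, which have finite $H_\chi$. Because $r\ge2$, both transformations along the lines are Bernoulli shifts of infinite entropy. They are conjugate by [Or70b], and proposition \ref{prop:slide} applies.
\end{proof}

\end{document}
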